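# Rotor walk in high dimensions: transience, linear range and a Brownian limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all sufficiently large $d$ and every rotor mechanism, rotor walk on $\mathbb Z^d$ with independent uniform initial rotors is transient, has linearly growing range, and satisfies an invariance principle. The same proof gives infinite trajectories in the fully occupied Lorentz mirror model in high dimensions.

## 1. Introduction

Let $\mathcal E=\{\pm e_1,\dots,\pm e_d\}$, and fix a cyclic permutation $\mathsf c$ of $\mathcal E$, called the *mechanism*. Each site of $\mathbb Z^d$ carries a rotor in $\mathcal E$, and the initial rotors are independent and uniform. A walker starts at the origin. At each step it applies $\mathsf c$ to the rotor at its position and moves in the new direction. Its trajectory $(X_t)$ is the *uniform rotor walk*.

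Priezzhev, Dhar, Dhar and Krishnamurthy [PDDK] predicted displacement of order $t^{1/3}$ in the plane and diffusive motion for $d>2$; see also [Dh, §11.1]. The best previous results are as follows.

- Florescu, Levine and Peres [FLP] proved that every rotor walk on $\mathbb Z^d$ visits at least $ct^{d/(d+1)}$ sites in $t$ steps.
- Bou-Rabee and Peres [BP] settled the planar case. The clockwise uniform rotor walk is recurrent, has range of order $t^{2/3}$, and has a limit shape.
- For $d\ge3$, transience is known for special initial rotors, such as aligned ones [FGLP] or those given by the wired spanning forest [Ch]. Recurrent initial configurations exist in every dimension [AH2].
- Uniform rotors are understood on regular trees [AH1].

To my knowledge, the uniform rotor walk on $\mathbb Z^d$ was not known to be transient for any $d$.

**Theorem 1.** There is $d_0$ such that the following hold for every $d\ge d_0$ and every mechanism.

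1. The uniform rotor walk is almost surely transient. The probability that it ever returns to the origin tends to $0$ as $d\to\infty$.
2. Almost surely, $\#\{X_0,\dots,X_t\}/t\to\kappa$. The limit $\kappa>0$ is deterministic and tends to $1$ as $d\to\infty$.
3. There are $v\in\mathbb R^d$ and a matrix $\Sigma\ge I/(2d)$ such that $n^{-1/2}(X_{\lfloor ns\rfloor}-nsv)_{s\ge0}$ converges in law to Brownian motion with covariance $\Sigma$.

The limits as $d\to\infty$ are uniform in the mechanism. If $\mathsf c(-e)=-\mathsf c(e)$ for all $e$, then $v=0$ and $\mathbb E|X_t|_2^2\sim t\operatorname{tr}\Sigma$.

The last case includes the analogue of the clockwise mechanism, $e_1\to\dots\to e_d\to-e_1\to\dots\to-e_d\to e_1$.

In the *fully occupied Lorentz mirror model*, each site carries an independent uniform perfect matching of its $2d$ edges. A light ray arriving along an edge leaves along its partner.

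**Theorem 2.** For $d\ge d_0$, this model almost surely has infinite trajectories. The probability that a given edge lies on one tends to $1$ as $d\to\infty$.

For mirrors of low density and $d\ge4$, Elboim, Gloria and Hernández [EGH] proved diffusive behaviour up to a long finite time. Theorem 2 concerns full density and infinite time. Our $d_0$ is very large, and the small dimensions $d\ge3$ remain open for both models.

**Method.** We use the inductive scheme of Elboim and Sly [ES]. If there are many *relaxed* times, from which the walk is likely to avoid its past, then the walk is close to a sum of independent pieces. We also use the idea of Elboim and Kozma [EK] that a capacity bound prevents dense clumps in the range.

Their work on once-reinforced walk has a small parameter at fixed $d$, full lattice symmetry, and new randomness at every step. Here the only small parameter is $1/d$, the mechanism need not be symmetric, and every step from a previously visited site is forced. We proceed in three stages.

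- In §4 we project to a *fixed* dimension, by a map that kills the drift. All constants are then independent of $d$.
- In §5 one capacity argument shows that the projected range is sparse above scale $(\log n)^{1/10}$. Below that scale, escapes can be forced with probability $n^{-o(1)}$. A second capacity argument uses this to control the fibres of the projection.
- In §6 we show that the walk leaves behind many straight, isolated stretches, which we call gates. They prevent it from following its old trace for long, and this closes the induction.

## 2. Setting and elementary facts

### Walks driven by local rules

A *rule* $\omega$ maps finite nonempty sequences in $\mathcal E$ to $\mathcal E$. Let $(\omega_x)_{x\in\mathbb Z^d}$ be i.i.d. rules. Suppose the walker is at $x$ for the $i$th time, and its arrivals there were by steps $a_1,\dots,a_i$. Then its next step is $\omega_x(a_1,\dots,a_i)$. Under $\mathbb P_e$ the walker starts at $0$ with a fictitious arrival step $e$.

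Call $\omega$ *sealed for $a$* if $\omega(a,a')\ne-a$ for all $a'$. This says that the second exit does not retrace the first arrival. We assume:

- **(R1)** For every sequence $(a_i)$, any $2d$ consecutive terms of $\omega(a_1),\omega(a_1,a_2),\dots$ are distinct.
- **(R2)** $\mathbb P(\omega(a)=b)\ge 1/(2d)$ whenever $b\neq-a$.
- **(R3)** $\mathbb P(\omega\text{ is not sealed for }a)\le1/d$ for every $a$.

The uniform rotor walk satisfies these conditions, because its first and second exits are each uniform. We prove parts 1–3 of Theorem 1 for every walk satisfying (R1)–(R3).

Fix
$$\alpha=10^6,\qquad k=10\alpha,\qquad q=100\alpha .$$
Unless stated otherwise, constants $C,c>0$ are absolute. In particular, they do not depend on $d$, on $e$, or on the law of the rules. We require $d$ to be large at finitely many places, always with an absolute threshold. Time intervals consist of integers, and $X[a,b]=\{X_j:a\le j\le b\}$.

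Let $\mathcal F_j$ be generated by $X_0,\dots,X_j$ and the rules on $X[0,j)$. Call $j$ *fresh* if $X_j\notin X[0,j)$.

At a fresh time $j$, resample the rules on $X[0,j)$ and run a new walk $X_j+Y^j$ from $X_j$, with the same arrival step $a$. Given $\mathcal F_j$, the *restarted walk* $Y^j$ has law $\mathbb P_a$. Moreover,
$$X_{j+i}=X_j+Y^j_i\quad\text{up to and including the first entry into }X[0,j).\tag{1}$$
We use (1) throughout.

By (R2), the law of $\omega(a)$ has atoms of size at most $1/d$, and it is within $1/(2d)$ of uniform in total variation. Considering the first offending step gives, for any set $A$,
$$\mathbb P_e\big(X[1,t]\cap A\ne\emptyset\ \text{ or }\ X_0,\dots,X_t\text{ are not distinct}\big)\le t(t+\#A)/d.\tag{2}$$
It also follows that the first $t$ steps are within $2t^2/d$ of simple random walk in total variation.

**Lemma 3.** A segment of the walk that visits only $j$ distinct sites has at most $3j^3$ steps.

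*Proof.* Let $N(x,y)$ count the steps of the segment from $x$ to $y$, and let $f(x)=\min_{y\sim x}N(x,y)$. By (R1), $N(x,y)\le f(x)+1$. For $U=\{f\ge i\}$ with $i\ge1$, exits from $U$ and entrances to $U$ alternate, so
$$\sum_{x\in U,\ y\notin U,\ x\sim y}\big(N(x,y)-N(y,x)\big)\le1 .$$
Each summand is at least $f(x)-f(y)-1\ge0$. Hence $f$ changes by at most $2$ across any edge. Every site is within distance $j$ of an unvisited site, so $f\le2j$. At most $j^2$ directed edges are used, each at most $2j+1$ times. ∎

**Lemma 4.** Let $T\ge1$, and suppose that at most $T$ of the events $E_0,\dots,E_n$ can occur together. Then
$$\mathbb P\Big(\sum_j\mathbb P(E_j\mid\mathcal F_j)>T\log^2n\Big)\le Ce^{-c\log^2n}.$$

*Proof.* Put $p_j=\mathbb P(E_j\mid \mathcal F_j)$. For any stopping time $\sigma$ we have $\mathbb E[\sum_{j\ge\sigma}p_j\mid\mathcal F_\sigma]\le T$. So this tail sum exceeds $2T$ with conditional probability at most $1/2$.

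Cut the sum into successive blocks, ending each block as soon as its sum exceeds $2T$. Each block has sum at most $3T$. The probability that $i$ blocks are completed is at most $2^{-i}$. ∎

### The induction statement

Call $j\le n$ *$n$-relaxed* if it is fresh and
$$\mathbb P\big(X(j,n]\cap X[0,j]=\emptyset\mid\mathcal F_j\big)\ge 9/10 .$$

> **G(n).** For every $e$, with $\mathbb P_e$-probability at least $1-n^{-q}$, every interval $[j,j+n^{0.01}]$ with integer $0\le j\le n-n^{0.01}$ contains an $n$-relaxed time.

**Proposition 5.** There are absolute constants $n_0,d_1$ such that, for $n>n_0$ and $d\ge d_1$, the statements G(1), …, G(n−1) imply G(n).

The proof occupies §§3–6. Once $n_0$ is fixed, (2) gives G(n) for all $n\le n_0$ when $d$ is large. Indeed, every fresh time is then $n$-relaxed, and all times up to $n_0$ are fresh with probability at least $1-n_0^2/d$. So G(n) will hold for every $n$ when $d\ge d_0$.

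## 3. From relaxed times to Brownian motion

Put $\bar X_j=(X_j,\#X[0,j]-1)\in\mathbb Z^{d+1}$.

**Lemma 6.** Assume G(s), and let $s=u+t$. For any $e,e'$, one can couple $X\sim\mathbb P_e$ with $Y\sim\mathbb P_{e'}$ so that $Y$ is independent of $\mathcal F_u$ and
$$\Delta=\max_{j\le t}|\bar X_{u+j}-\bar X_u-\bar Y_j|_1$$
satisfies $\mathbb P(\Delta>Cs^{0.02})\le Cs^{-q}$. In particular, $\|\Delta\|_{L^q}\le Cs^{0.02}$.

*Proof.* Run $X$ to time $u$, and start $Y$ at time $0$. Then repeat the following two phases.

First, advance each walk separately until it is at an $s$-relaxed time. Call the sites it has visited so far, including its current site, *old*.

Second, play a *round*. Sample the rules at the two current sites so that the next steps agree with probability at least $1-1/d$. Afterwards, use identical rules at corresponding new sites. The round *fails* and ends if the first steps differ or if either walk steps onto one of its old sites. Before the failing step, $\bar X$ and $\bar Y$ have identical increments, which we call *matched*.

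Stop when either walk reaches time $s$, and complete both independently. Each rule has the correct conditional law when it is revealed. So the marginals are correct, and $Y$ is independent of $\mathcal F_u$.

A round fails with conditional probability at most $1/5+1/d\le1/2$. By G(s), outside an event of probability $Cs^{-q}$, there are at most $s^{0.01}$ rounds and each separate advance takes at most $s^{0.01}$ steps. Each walk then makes at most $L=Cs^{0.02}$ unmatched steps before we stop, and there are at least $t-L$ matched steps.

For $j\le t$, the first $j$ increments of either walk in the coupling therefore consist of the first $(j-L)^+$ matched increments and at most $L$ others. Hence $\Delta\le4L$. The $L^q$ bound follows because $\Delta\le4s$ always. ∎

Let $W_j\in\mathbb R^p$ be the image of $\bar X_j$ under a linear map that sends each basis vector to a vector of length at most $1$. Let $\mu_t$ and $\Gamma_t$ be the mean and covariance of $W_t$ under $\mathbb P_{e_1}$.

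**Lemma 7.** Assume G(s) for all $s\le N$, and put $v_N=\mu_N/N$ and $\Sigma_N=\Gamma_N/N$. The following hold, with constants that may depend on $p$.

(a) For $1\le t\le N$,
$$|\mu_t-tv_N|\le Ct^{0.02},\qquad \|W_t-\mu_t\|_{L^q}\le Ct^{0.51},\qquad|\Gamma_t-t\Sigma_N|\le Ct^{0.53}.$$

(b) Suppose $\Sigma_N\ge\rho I$ with $\rho>0$, and let $u\le2t$ and $u+t\le N$. Under any $\mathbb P_e$, there is a coupling with a Brownian motion $B$ of covariance $\Sigma_N$, independent of $\mathcal F_u$, such that
$$\Big\|\max_{j\le t}|W_{u+j}-W_u-jv_N-B_j|\Big\|_{L^q}\le C_\rho\, t^{0.39}.$$

*Proof.* We start with an elementary fact. Suppose $a_0=0$, $0<\beta<1$, and $|a_{u+t}-a_u-a_t|\le K(u+t)^\beta$ whenever $u+t\le N$. Then
$$|a_t-ta_N/N|\le C_\beta Kt^\beta.\tag{3}$$
To see this, subtract a linear function so that $a_N=0$, and let $M=\max_{t\ge1}|a_t|/t^\beta$. For $t\le N/2$, comparison with $a_{2t}$ gives $|a_t|\le2^{\beta-1}(M+K)t^\beta$. For $t>N/2$, use $|a_t|\le|a_{N-t}|+KN^\beta$. Thus $M\le2^{\beta-1}(M+K)+2K$, which proves (3).

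Now iterate Lemma 6. If $s=u+t_1+\dots+t_J\le N$, the increments after time $u$ are uniformly close to a concatenation of independent $\mathbb P_{e_1}$-walks of lengths $t_1,\dots,t_J$. These walks are independent of $\mathcal F_u$, and the error is at most $CJs^{0.02}$ in $L^q$.

(a) The bound on the means follows from Lemma 6 and (3).

Let $M_t=\|W_t-\mu_t\|_{L^q}$ under $\mathbb P_{e_1}$. For $t\ge J$, split $t$ into $J$ nearly equal parts. The Marcinkiewicz–Zygmund inequality gives
$$M_t\le C\sqrt J\max_{t'\le2t/J}M_{t'}+CJt^{0.02}.$$
Fix $J>2$ with $C\sqrt J(2/J)^{0.51}\le1/2$. Induction on $t$ gives $M_t\le Ct^{0.51}$, and Lemma 6 with $u=0$ transfers this bound to every $\mathbb P_e$.

Cauchy–Schwarz now gives $|\Gamma_{u+t}-\Gamma_u-\Gamma_t|\le C(u+t)^{0.53}$, and (3) finishes (a).

(b) We use a theorem of Götze and Zaitsev [GZ]: i.i.d. centred vectors $\xi_1,\dots,\xi_J\in\mathbb R^p$ with identity covariance can be coupled with i.i.d. standard Gaussian vectors $g_i$ so that
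$$\mathbb E\max_{j\le J}\Big|\sum_{i\le j}(\xi_i-g_i)\Big|^q\le C(p,q)\,J\,\mathbb E|\xi_1|^q .$$

We may assume that $t$ is large. Use $J\le t^{1/4}$ blocks of length $b=\lceil t^{3/4}\rceil$ and one shorter block. Apply the theorem to the standardized increments of the full blocks, and interpolate with Brownian bridges. By (a), the errors in $L^q$ are as follows.

- Concatenating, and replacing $\mu_b$ by $bv_N$, costs $Ct^{0.27}$.
- The Gaussian coupling costs $CJ^{1/q}b^{0.51}$.
- Replacing $\Gamma_b^{1/2}$ by $(b\Sigma_N)^{1/2}$ costs $C\sqrt J\,b^{0.03}$.
- Oscillations within blocks cost $Ct^{1/q}b^{0.51}$.

Each of these is at most $Ct^{0.39}$. ∎

## 4. A projection to fixed dimension

Throughout §§4–6, $n$ is large and G(s) holds for all $s<n$.

Partition $\{1,\dots,d\}$ into sets $I_0,\dots,I_k$ whose sizes differ by at most one. Define $\pi:\mathbb Z^d\to\mathbb Z^{k+1}$ by $\pi_i(x)=\sum_{l\in I_i}x_l$. Apply Lemma 7 to $W=\pi X$ with $N=n-1$.

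For fixed $t$, comparison with simple random walk gives $\Gamma_t/t\to I/(k+1)$ as $d\to\infty$. Taking $t$ to be a large constant in Lemma 7(a), we obtain $cI\le\Sigma_N\le CI$.

Relabel the sets so that coordinate $0$ of $v_N$ has the largest modulus. Then $(v_N)_i=c_i(v_N)_0$ for some $c_i\in[-1,1]$. Define
$$\varphi(x)=\big(\pi_i(x)-c_i\pi_0(x)\big)_{i=1}^k\in\mathbb R^k .$$
This deterministic linear map removes the drift.

From now on, $|\cdot|$ and $\operatorname{dist}$ refer to the sup norm on $\mathbb R^k$, and $Q(x,R)=\{y:|y-x|\le R\}$. Every step of $X$ moves $\varphi X$ by at most $1$.

A *class* is one of the $2k$ sets $\{e_l:l\in I_i\}$ or $\{-e_l:l\in I_i\}$, where $1\le i\le k$. All steps in a class move $\varphi X$ by the same signed coordinate vector.

Let $\|\cdot\|$ be the Euclidean norm on $\mathbb R^k$ for which the image of the Brownian motion of Lemma 7 is standard. It is equivalent to $|\cdot|$, with absolute constants. Lemma 7(b) and Markov's inequality give, for $u\le t$ and $u+t\le n$,
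$$\mathbb P_e\Big(\max_{j\le t}\|\varphi X_{u+j}-\varphi X_u-B_j\|>t^{0.4}\Big)\le Ct^{-\alpha},\tag{4}$$
where $B$ is standard and independent of $\mathcal F_u$. The case $u+t=n$ is allowed because one extra step changes the $L^q$ error by $O(1)$.

The density of $B_t$ is at most $Ct^{-k/2}$. So for each fixed $K$,
$$\sup_z\mathbb P_e\big(|\varphi X_t-z|\le Kt^{0.4}\big)\le C_Kt^{-\alpha},\qquad 1\le t\le n.\tag{5}$$

The next lemma lets the walk travel from the surface of an empty ball towards its centre.

**Lemma 8.** Let $z\in\mathbb R^k$ and $R=\|z\|$, with $R$ larger than an absolute constant and $2R^2\le n$. There is $u\le2R^2$ such that
$$\mathbb P_e\big(\|\varphi X_j-z\|<R\text{ for }1\le j\le u,\ \ \|\varphi X_u-z\|\le R/10\big)\ge cR^{-2}.$$

*Proof.* Let $D(y)=R-\|y-z\|$. Suppose $D(y)\ge\rho$, where $0\le\rho\le R/2$. Let $\theta$ be a unit vector pointing from $y$ towards $z$. The ball of radius $R/4$ centred at $y+R\theta/4$ lies in $\{D\ge\rho\}$. Hence, for every $b$,
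$$D(y+b)\ge\rho+R/4-\|b-R\theta/4\|\ge\rho+\langle\theta,b\rangle-2\|b\|^2/R.\tag{6}$$
Let $E(u)$ be the event that $D(\varphi X_j)>0$ for $1\le j\le u$ and $D(\varphi X_u)\ge\sqrt u$.

*Passing to a larger scale.* Let $\Lambda$ be a large integer, and put $t=(\Lambda-1)u$. For a unit vector $\theta$, consider the event
$$\min_{j\le t}\langle\theta,B_j\rangle\ge-\sqrt u/2,\qquad\langle\theta,B_t\rangle\ge\sqrt{\Lambda u}.$$
By the reflection principle, it has probability at least $c\Lambda^{-1/2}$. Fix $\Lambda$ so that this is at least $3/\Lambda$.

Next fix $\varepsilon\le1/(4\Lambda)$ so small that, whenever $u\le\varepsilon R^2$, the bound $\max_{j\le t}2\|B_j\|^2/R\le\sqrt u/4$ fails with probability at most $1/\Lambda$. By (4) and (6), for all large $u\le\varepsilon R^2$,
$$\mathbb P(E(\Lambda u))\ge(2/\Lambda)\,\mathbb P(E(u))-Cu^{-\alpha}.$$
So for such $u$, the bound $\mathbb P(E(u))\ge1/u$ implies $\mathbb P(E(\Lambda u))\ge1/(\Lambda u)$.

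*The first scale.* Let $S$ be simple random walk, and put $\eta_j=\langle z/R,\varphi S_j\rangle$. The increments of $\eta$ are symmetric, bounded by $C$, and have variance at least $c$. Hence $\mathbb P(\eta_1\ge c')\ge c'$ for some $c'>0$.

By the Sparre Andersen theorem, $\min_{1\le j\le u}(\eta_j-\eta_1)\ge0$ with probability at least $cu^{-1/2}$. By the Berry–Esseen theorem, $\eta_u-\eta_1\ge2\sqrt u$ with probability at least $c$ when $u$ is large. All three events are increasing in the increments. By Harris's inequality, they occur together with probability at least $cu^{-1/2}$.

Fix a large $u_0$ for which this exceeds $2/u_0$. For large $d$ and $R$, comparison with $S$ and (6) with $y=0$, $\rho=0$ give $\mathbb P(E(u_0))\ge1/u_0$.

*The last scale.* Iterating, we obtain $u\in(\varepsilon R^2,R^2/4]$ with $\mathbb P(E(u))\ge1/u$. On $E(u)$, we have $D\ge\sqrt\varepsilon R$ along the segment from $\varphi X_u$ to $z$. With probability at least $c$, Brownian motion traverses this segment in time $\lceil R^2\rceil$ with uniform error at most $\sqrt\varepsilon R/20$. One more application of (4) proves the lemma. ∎

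## 5. The range is sparse

We use the scales
$$\tau=\lceil(\log n)^{1/10}\rceil,\qquad h=\tau^3,\qquad\ell=\tau^9,\qquad m=\lfloor n^{1/10000}\rfloor,\qquad r=\lceil m^{1/10}\rceil .$$
Thus $\tau\ll h\ll\ell\ll r\ll m$, and $e^{C\ell}=n^{o(1)}$.

A *$t$-cell* is a half-open cube of the grid $t^{0.4}\mathbb Z^k$. Call $A\subset\mathbb Z^d$ *light* if, for all integers $t\ge\tau$ and all $x\in\mathbb Z^k$, the set $\varphi A\cap Q(x,3t)$ meets at most $t^{30}$ of the $t$-cells.

**Lemma 9.** Let $y\in\mathbb Z^d$ and $A,S\subset\mathbb Z^d$ be deterministic. Under any $\mathbb P_e$:

(a) If $A$ is light and $t_1\ge\tau$, the probability that $\operatorname{dist}(\varphi(y+X_t),\varphi A)\le t^{0.4}$ for some $t\in[t_1,n]$ is at most $Ct_1^{31-\alpha}$.

(b) Suppose $A$ is light and $\operatorname{dist}(\varphi y,\varphi A)\ge\tau$. Suppose also that, for every $t$, at most $kt+1$ sites of $S$ project into $Q(\varphi y,t)$. Then $y+X[1,n]$ meets $A\cup S$ with probability at most $1/10$.

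(c) If $\#A\le n+1$, the probability that $\operatorname{dist}(\varphi(y+X_t),\varphi A)\le20h$ for some $t\in[r,n]$ is at most $n^{-8}$.

(d) If $R\ge\tau$, the probability that $|\varphi X_t|\le5R$ for some $t\in[R^3,n]$ is at most $CR^{3(1-\alpha)}$.

*Proof.* For (a), at time $t$ only the part of $\varphi A$ in one cube $Q(x,3t)$ matters. Apply (5) to each of its cells and sum over $t$. Parts (c) and (d) are union bounds from (5), using $Cnr^{1-\alpha}\le n^{-8}$ for (c).

For (b), the set $A$ cannot be reached before time $\tau$, so (a) bounds its contribution. For any $t_1$, (2) and (5) bound the probability of hitting $S$ by $Ct_1^2/d+Ct_1^{2-\alpha}$. Take $t_1$ to be a large constant, and then take $d$ large. ∎

For integers $R\in[\tau,n]$, define the *escape probability*
$$\lambda_j(R)=\mathbb P\Big(X[j,j+n]\cap X[0,j)=\emptyset,\ \ |\varphi X_{j+i}-\varphi X_j|>2R\text{ for }2R^3\le i\le n\ \Big|\ \mathcal F_j\Big).$$
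This is a function of the history up to time $j$. By (1), at a fresh time we may bound it below by requiring an independent restarted walk to avoid any set containing $X[0,j)$. We will do this pathwise, treating the realized range at a later time as a fixed set.

The event defining $\lambda_j(R)$ can occur for at most $2R^3$ times $j\le n$ with $\varphi X_j\in Q(x,R)$. Apply Lemma 4 and take a union bound over $R$ and $|x|\le2n$. With probability at least $1-n^{-2q}$,
$$\sum_{j\le n:\ \varphi X_j\in Q(x,R)}\lambda_j(R)\le2R^3\log^2n\qquad\text{for all }x\in\mathbb Z^k,\ \tau\le R\le n.\tag{7}$$

For a visited site $w$, write $j(w)$ for the time of its first visit.

**Lemma 10.** If (7) holds, then $X[0,n]$ is light.

*Proof.* Suppose not, and let $A$ be the range of the longest light initial segment. Adding a site adds at most one cell. So there are $t\ge\tau$ and $x\in\mathbb Z^k$ such that $\varphi A\cap Q(x,3t)$ meets exactly $t^{30}$ of the $t$-cells. In particular, $t^{30}\le n+1$.

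Choose one point of $\varphi A\cap Q(x,3t)$ in each of these cells, and call the resulting set $A'$. Put $s=t^{0.4}$, and let $\delta(z)$ be the $\|\cdot\|$-distance from $z$ to $\varphi A$. Define
$$Z=\Big\{z\in Q(x,4t):\ 10s<\delta(z)\le11s,\ \ \mathbb P\big(\delta(z+B_i)>10s\text{ for }0\le i\le t\big)\ge\tfrac1{4t}\Big\}.$$

*Step 1: $Z$ meets many cells.* Fix $a\in A'$. With probability at least $1/2$, both of the following hold:

- $|B_i|\le t$ and $\|B_i-B_{i-1}\|\le s$ for $1\le i\le2t$;
- $\delta(a+B_i)>10s$ for $t\le i\le2t$.

The first follows from Gaussian tail bounds. For the second, only $\varphi A\cap Q(x,5t)$ then matters. By lightness it meets at most $Ct^{30}$ cells, and at a given time each cell is approached within $10s$ with probability at most $Ct^{-\alpha}$.

On this event, consider the time just after the last $i\le2t$ with $\delta(a+B_i)\le10s$. This time lies in $[1,t]$. The position then has $\delta\in(10s,11s]$, and $\delta>10s$ for the next $t$ steps. The Markov property at each fixed time gives
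$$\tfrac12\le\sum_{i=1}^t\Big(\mathbb P(a+B_i\in Z)+\tfrac1{4t}\Big).$$
Now sum over $a\in A'$. For any value of $B_i$, a cell contains at most $2^k$ points of $A'+B_i$. Therefore $Z$ meets at least $ct^{29}$ cells.

*Step 2: many sites have a good chance to escape.* For $z\in Z$, choose $w\in A$ with $\|\varphi w-z\|=\delta(z)$. Each $w$ serves boundedly many cells. We thus obtain at least $ct^{29}$ distinct sites $w$, all projecting into $Q(x,5t)$.

Fix such a pair $z,w$, and restart the walk at $w$. The open ball of radius $\delta(z)$ about $z$ misses $\varphi A$. By Lemma 8, with probability at least $cs^{-2}$, the projected walk stays in this ball at all positive times up to a fixed $u\le Cs^2\le t$, and ends within $1.1s$ of $z$.

Apply (4) to the next $t$ steps and use the definition of $Z$. The walk then avoids $A$ during $[1,u+t]$ with probability at least $cs^{-2}/(4t)-Ct^{-\alpha}$. Lemma 9(a) and (d) handle the later times. Consequently
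$$\lambda_{j(w)}(5t)\ge ct^{-1.8}-Ct^{31-\alpha}\ge t^{-2}.$$

The sum in (7) with $R=5t$ is therefore at least $ct^{27}$. This exceeds $250t^3\log^2n$, because $t^{24}\ge(\log n)^{2.4}$. That contradicts (7). ∎

Lightness does not bound the number of sites in a fibre of $\varphi$. For that we need a second kind of escape. Assume (7) for the rest of this section, and put $A=X[0,n]$. Let $\psi(w)\in\mathbb Z^k$ be the coordinatewise integer part of $\varphi w$.

Call $z\in\mathbb Z^k$ *deep* if $\operatorname{dist}(z,\varphi A)\ge\tau+1$. For $y\in\mathbb Z^k$, the cube $Q(y,h/2)$ contains more than $h^{30}$ of the $h$-cells. By lightness, one of them misses $\varphi A$. Since $h^{0.4}\gg\tau$, it follows that
$$Q(y,h)\text{ contains a cube }Q(z,1),\ z\in\mathbb Z^k,\text{ all of whose lattice points are deep.}\tag{8}$$

A *route* is a nearest-neighbour path $\gamma_0,\dots,\gamma_L$ in $\mathbb Z^k$ that is monotone in each coordinate, ends at a deep point, and has $|\gamma_L-\gamma_0|\le h$. Thus $L\le kh$, and any terminal part of a route is a route.

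If $\psi w=\gamma_0$, a *lift* of $\gamma$ from $w$ is a path in $\mathbb Z^d$ starting at $w$ whose successive steps lie in the classes corresponding to the steps of $\gamma$. Its image under $\psi$ is $\gamma$. Let $\epsilon(w,\gamma)$ be the fraction of lifts that avoid $A$ at all positive times.

**Lemma 11.** Assume (7), and let $h\le R\le n/3$ be an integer.

(a) If $w\in A$ and $\gamma$ is a route from $\psi w$, then both $\lambda_{j(w)}(R)$ and $\lambda_{j(w)}(3R)$ are at least $e^{-Ch}\epsilon(w,\gamma)$.

(b) For every $x\in\mathbb Z^k$, at most $R^3e^{Ch}\log^2n$ sites of $A$ project into $Q(x,R)$.

*Proof.* (a) If $j(w)=0$, the past is empty and Lemma 9(d) suffices. Otherwise, note that there are at least $(d/2k)^L$ lifts. A lift that avoids $A$ visits only new sites and never backtracks. By (R2), it is followed with probability at least $(2d)^{-L}$.

At the end of such a lift, apply Lemma 9(b), with $S$ the lift, and Lemma 9(d). Since $L\le R^3$, the required escape then occurs with conditional probability at least $1/2$. This gives the lower bound $\frac12(4k)^{-L}\epsilon(w,\gamma)$.

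(b) Fix $y\in\mathbb Z^k$ and a route $\gamma$ from $y$, which exists by (8). Let $\xi_i$ be the displacement after $i$ steps of a uniformly chosen lift. The increments of $\xi$ are independent. For $a\in A$ with $\psi a=y$, decompose according to the last visit of $a+\xi$ to $A$:
$$1=\sum_{i=0}^L\ \sum_{w\in A:\ \psi w=\gamma_i}\mathbb P(a+\xi_i=w)\,\epsilon(w,\gamma[i,L]).$$
Sum over $a$, using $\sum_a\mathbb P(a+\xi_i=w)\le1$ and part (a). This gives
$$\#\{a\in A:\psi a=y\}\le e^{Ch}\sum_{w\in A:\ |\psi w-y|\le h}\lambda_{j(w)}(3R).$$
Finally, sum over lattice points $y\in Q(x,R)$. Each $w$ appears at most $(2h+1)^k$ times and projects into $Q(x,3R)$. Now apply (7). ∎

## 6. Gates and the induction step

Call a time $u\ge\ell$ a *gate* if the following hold.

- **(g1)** The $2\ell$ steps between times $u-\ell$ and $u+\ell$ all lie in one class. We call this part of the walk the *run*.
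- **(g2)** For $|j-u|<\ell$, the rule at $X_j$ is sealed for $X_j-X_{j-1}$.
- **(g3)** If $j\le u\le j'\le u+m$ and $|\varphi X_j-\varphi X_{j'}|\le20h$, then $j,j'\in[u-\ell,u+\ell]$.

Call $j$ *free* if $X[j,j+m]\cap X[0,j)=\emptyset$.

Every gate is free, by (g1) and (g3). If $X[0,n]$ is light, every gate $u\le n$ is $n$-relaxed. To see this, apply Lemma 9(b) with $A=X[0,u-\ell)$ and $S=X[u-\ell,u]$.

Call $j$ a *defect* if it is free but $(j+2\ell,j+m]$ contains no gate. This event belongs to $\mathcal F_{j+2m}$.

**Lemma 12.** For $j\le n$, we have $\mathbb P(j\text{ is a defect}\mid\mathcal F_j)\le n^{-2}$.

*Proof.* We first show that
$$\mathbb P_e\big([r,m]\text{ contains no gate}\big)\le n^{-7}.\tag{9}$$
Define a *pregate* in the same way as a gate, but with $r$ in place of $m$ in (g3). Call $i$ a *record* if $|\varphi X_i|>|\varphi X_{i'}|$ for all $i'<i$.

Suppose that $i\le m/2$ is a record and $X[0,i]$ is light. Choose the class that points outward in a coordinate attaining $|\varphi X_i|$. Successive steps in this class reach new sites. At each of them, by (R2) and (R3), the next step lies in the class and the rule is sealed with probability at least
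$$\frac{\lfloor d/(k+1)\rfloor-1}{2d}-\frac1d\ge\frac1{4k}.$$
So $u=i+\ell$ satisfies (g1) and (g2) with conditional probability at least $(4k)^{-2\ell}$.

In that case, (g3) holds for $j'\le u+\ell$, and $\operatorname{dist}(\varphi X_{u+\ell},\varphi X[0,u])\ge\ell$. By Lemma 9(b), the walk restarted at $u+\ell$ avoids the past for $n$ steps with probability at least $9/10$.

The restarted walk cannot come within $20h$ of $\varphi X[0,u]$ in fewer than $\ell/2$ steps. Since $(\ell/2)^{0.4}\ge20h$, it does so at a later time up to $n$ with probability at most $C\ell^{31-\alpha}$. Here we use Lemma 9(a) for $X[0,i]$, and (5) for the other $\ell$ sites.

Hence $u$ is a pregate with conditional probability at least $\frac12(4k)^{-2\ell}=n^{-o(1)}$, given $\mathcal F_i$. The outcome is known by time $i+2r$.

By (5), outside an event of probability $Cm^{-\alpha}$, there are at least $cm^{0.4}$ records by time $m/2$. We can then select at least $m^{1/4}$ of them successively, as stopping times, all at least $r$ and spaced at least $2r$ apart. By Lemma 10, the probability that $[r,m]$ contains no pregate is at most
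$$Cm^{-\alpha}+n^{-2q}+\exp\big(-m^{1/4}n^{-o(1)}\big).$$

If $u$ is a pregate, then $X$ follows $Y^u$ for $r$ steps. If in addition $Y^u$ avoids the event in Lemma 9(c) with $A=X[0,u]$, then $u$ is a gate. A union bound over $u\le m$ proves (9).

Now let $j\le n$ be fresh. Outside an event of conditional probability $n^{-7}+n^{-8}$, the walk $Y^j$ has a gate $u\in[r,m]$ and avoids the event in Lemma 9(c) with $A=X[0,j]$. If $j$ is also free, then $X$ follows $Y^j$ for $n$ steps, and $j+u$ is a gate of $X$. Since $r>2\ell$, the time $j$ is not a defect. ∎

**Lemma 13.** With probability at least $1-n^{-q}$, the set $X[0,n]$ is light and every interval in G(n) contains a gate.

Since gates are then $n$-relaxed, this proves Proposition 5.

*Proof.* **Step 1: the probabilistic input.** Let $K=q+1$. We work on the event where the following three statements hold.

- The bound (7) holds.
- There are no $K$ defects in $[0,n]$ at mutual distances at least $2m$.
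- For every interval $[a,b]\subset[0,n]$ without free times, $\sum_{j=a}^b\lambda_j(h)\le m\log^2n$.

By Lemma 12, the second statement fails with probability at most $((n+1)n^{-2})^K$.

For the third, fix $a$. For $a\le j\le n$, let $E_j$ be the event that $j$ is free and $[a,j-m]$ contains no free time. At most $m$ of these events occur. The condition on $[a,j-m]$ is $\mathcal F_j$-measurable, and when it holds, $\mathbb P(E_j\mid\mathcal F_j)\ge\lambda_j(h)$. Apply Lemma 4 and take a union bound over $a$.

The total failure probability is at most $n^{-q}$ for large $n$. The rest of the proof is deterministic. By Lemma 10, the set $A=X[0,n]$ is light.

**Step 2: good and bad times.** Let $u_1$ be the first gate in $[0,n]$. Let $u_{i+1}$ be the first gate in $(u_i+2\ell,n]$, for as long as one exists. Call $i$ *linked* if $u_{i+1}$ exists and $u_{i+1}\le u_i+m$.

The *good* times are the $u_i$, together with the times in $[u_i,u_{i+1}]$ for linked $i$. The other times in $[0,n]$ are *bad*. A *gap* is a maximal interval of bad times.

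Every gap, except possibly the first and the last, has the form $(u_i,u_{i+1})$ with $u_i$ a defect. These defects are more than $m$ apart. All defects in $[0,n]$ lie in fewer than $K$ intervals of length $2m$. So there are at most $C$ gaps.

A free time in a gap is either a defect or within $m$ of the gap's right end. Hence there are at most $Cm$ free bad times. The remaining bad times form at most $Cm$ intervals without free times. Therefore
$$\sum_{j\text{ bad}}\lambda_j(h)\le Cm^2\log^2n\le m^3.\tag{10}$$

**Step 3: the shape of the good trace.** Let $H$ be the set of sites visited at good times. Define

- a *neck* $\varphi X[u_i-5h,u_i+5h]$ for each $i$;
- a *bead* $\varphi X[u_i+5h,u_{i+1}-5h]$ for each linked $i$.

Every good time belongs to the time interval of a neck or a bead.

If $i<i'$, then (g3) at $u_{i'}$ gives $|\varphi X_{u_i}-\varphi X_{u_{i'}}|>20h$. So distinct necks are more than $10h$ apart.

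Distinct beads are at least $10h$ apart. Indeed, times $j$ and $j'$ in beads $i<i'$ satisfy $j\le u_{i'}-5h$ and $u_{i'}+5h\le j'\le u_{i'}+m$. By (g3), either their projections are more than $20h$ apart, or both times lie on the run at $u_{i'}$. In the second case the distance is $j'-j\ge10h$.

Each bead has diameter at most $m$, and each step moves $\varphi X$ by at most $1$. Consequently:

> **(∗)** Any time interval on which $\varphi X$ has diameter greater than $2m$ contains a time $t$ at which $\varphi X_t$ is more than $3h$ from every bead.

**Step 4: a bad time away from the beads yields a chance to escape.** Let $t<n$ be bad, with $\varphi X_t$ more than $3h$ from every bead. We claim that there is a bad time $j$ with
$$|\varphi X_j-\varphi X_t|\le3h,\qquad\lambda_j(h)\ge e^{-Ch}.\tag{11}$$

By Step 3, all sites of $H$ that project into $Q(\varphi X_t,3h)$ come from a single neck. Their images under $\psi$ therefore lie on one axis-parallel line $\mathcal L\subset\mathbb Z^k$. If there are no such sites, let $\mathcal L$ be any such line.

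First we find $x\in A\setminus H$ with $|\varphi x-\varphi X_t|\le1$. If $X_t\notin H$, take $x=X_t$.

Otherwise, $X_t=X_{j'}$ for a good time $j'$ within $5h$ of some $u_i$. By (g1) and (g3), $j'$ is the first visit to this site. Thus $t>j'$, and the second departure from the site leads to some $x\in A$.

By (R1), $x\ne X_{j'+1}$. By (g2), $x\neq X_{j'-1}$. The only sites of $H$ that can project within distance $1$ of $\varphi X_{j'}$ are $X_{j'-1}$, $X_{j'}$ and $X_{j'+1}$. Hence $x\notin H$.

Next we find a route $\gamma$ from $y=\psi x$ that avoids $\mathcal L$ at all positive times. Label the coordinates so that $\mathcal L=\{z:z_g=l_g\text{ for }g\ge2\}$. By (8), there is a deep $z\in Q(y,h)$ with $z_2\ne l_2$ and $z_3\ne l_3$. Move from $y$ to $z$ by adjusting one coordinate at a time, choosing the first coordinate as follows.

- If $y\in\mathcal L$, adjust coordinate $2$ first.
- If $y_g\ne l_g$ for some $g\ge2$, first adjust a coordinate in $\{2,3\}\setminus\{g\}$.

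In both cases the route is off $\mathcal L$ at all positive times.

Let $\gamma_p$ be the last point of this route in $\psi A$. If $p=0$, put $w=x$. If $p>0$, take any $w\in A$ with $\psi w=\gamma_p$. Then $|\varphi w-\varphi X_t|\le h+2\le3h$. Also $w\notin H$, since either $w=x$ or $\psi w\notin\mathcal L$. So $j(w)$ is bad.

Every lift of the rest of the route from $w$ avoids $A$ at positive times. Lemma 11(a) now gives (11) with $j=j(w)$.

**Step 5: gaps are short.** Suppose a gap contains at least $m^{60}+2$ times. Discard its last time, so that all remaining times are less than $n$. Let $x\in\mathbb Z^k$ be the value of $\psi X$ at the start of the gap.

By Lemma 3, the walk visits at least $m^{20}/2$ sites during the gap. By Lemma 11(b), only $m^{18}n^{o(1)}$ sites of $A$ project into $Q(x,m^6)$. So $\varphi X$ leaves this cube during the gap. In particular, it crosses each of the annuli
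$$\{z:4im\le|z-x|\le(4i+3)m\},\qquad1\le i\le m^4 .$$

By (∗) and Step 4, each crossing gives a bad time $j$ with $\lambda_j(h)\ge e^{-Ch}$ and with $\varphi X_j$ within $3h$ of that annulus. These times are distinct, because the annuli are $m$ apart. They contribute at least $m^4e^{-Ch}>m^3$ to the sum in (10), which is a contradiction.

Thus every gap has fewer than $m^{60}+2$ times. An interval that contains no $u_i$ lies within a gap or between two linked gates. Since $n^{0.01}\ge m^{100}$, every interval in G(n) contains a gate. ∎

## 7. Proofs of the theorems

Take $d_0$ large enough that G(n) holds for all $n$ and that $d_0^{1/4}>n_0$. The results of §§4–6 then hold for every $n>n_0$.

### Transience

By (5), $\sup_x\mathbb P_e(X_t=x)\le Ct^{-\alpha}$ for all $t\ge1$. By Borel–Cantelli, every site is visited only finitely often.

By (2), the return probability is at most $t^2/d+Ct^{1-\alpha}$ for every $t$. So it tends to $0$ as $d\to\infty$.

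### The range

Apply Lemma 7(a) to $W_t=\#X[0,t]-1$. The sequence $\mu_N/N$ is Cauchy, and its limit $\kappa$ satisfies
$$|\mu_t-\kappa t|\le Ct^{0.02},\qquad\|W_t-\kappa t\|_{L^q}\le Ct^{0.51}.$$
Borel–Cantelli gives $W_t/t\to\kappa$ almost surely.

By (2), $\kappa\ge1-t^2/d-Ct^{-0.98}$ for every $t$. Hence $\kappa\to1$ as $d\to\infty$, and $\kappa>0$ for large $d$.

### The invariance principle

Fix $d$, and apply Lemma 7(a) to $W=X$. We obtain $v_N\to v$ and $\Sigma_N\to\Sigma$, with $N|v_N-v|=O(N^{0.02})$. Once we show that $\Sigma\ge I/(2d)$, Lemma 7(b) with $u=0$ and $t=N$ gives the invariance principle. In the following argument, constants are again absolute.

Let $s\ge d^{1/4}$ and $u\le s$. Let $F$ be the event that $u$ is not fresh or that $X(u,s]$ meets $X[0,u]$. We claim that
$$\mathbb P_e(F)\le Cs^{0.03}/d.\tag{12}$$
Use the preceding sections with $n=s$, and put $g=\lceil s^{0.01}\rceil$. By Lemma 13, Lemma 9(c) and (2), the following hold outside an event of probability $Cs^{-7}+Cg^3/d$.

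- Either $u<g$, or $[u-g,u]$ contains a gate.
- For every fresh $j\le s$, the walk $Y^j$ avoids the event in Lemma 9(c) with $A=X[0,j]$.
- For every fresh $j\in[u-g,u]$, the first $2g$ steps of $Y^j$ are self-avoiding.

Let $j$ be such a gate, or let $j=0$ if $u<g$. Then $X$ follows $Y^j$ for $s$ steps and avoids $X[0,j)$. So $u$ is fresh, and $X(u,u+g]$ avoids $X[0,u]$. Since $g\ge r$, the second statement applied at $u$ excludes later intersections. This proves (12).

By Markov's inequality, $u$ fails to be $s$-relaxed with probability at most $10\,\mathbb P_e(F)$. Now consider the coupling of Lemma 6, and apply (12) to $X$ at time $u$ and to $Y$ at time $0$. Outside an event of probability $Cs^{0.03}/d$, the first round starts immediately and never fails, so $\Delta=0$. Together with the tail bound in Lemma 6, this gives
$$\|\Delta\|_{L^2}\le Cs^{0.04}/\sqrt d .$$

Fix a Euclidean unit vector $\zeta\in\mathbb R^d$. Let $\sigma_t$ be the standard deviation of $\zeta\cdot X_t$ under $\mathbb P_{e_1}$. For $t\ge t_1:=\lceil d^{1/4}\rceil$, we obtain $\sigma_{2t}\ge\sqrt2\,\sigma_t-Ct^{0.04}/\sqrt d$. Summing over dyadic scales,
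$$\sqrt{\zeta\cdot\Sigma\zeta}\ \ge\ \frac{\sigma_{t_1}}{\sqrt{t_1}}-\frac{Ct_1^{-0.46}}{\sqrt d}.\tag{13}$$

Consider paths of $t_1$ steps along distinct axes $i_1,\dots,i_{t_1}$, with $i_1\ne1$. By (R2), each has probability at least $(2d)^{-t_1}$, whatever the signs of its steps. Averaging over the signs gives
$$\sigma_{t_1}^2\ \ge\ d^{-t_1}\sum_{(i_1,\dots,i_{t_1})}\ \sum_{j=2}^{t_1}\zeta_{i_j}^2\ \ge\ \Big(1-\frac{Ct_1^2}{d}\Big)\frac{t_1-1}{d}.$$
With (13), this gives $\Sigma\ge I/(2d)$ for large $d$.

Finally, if $\mathsf c(-e)=-\mathsf c(e)$, then the uniform rotor walk has the same law as $-X$. Hence $\mathbb EX_t=0$ and $v=0$, and $\mathbb E|X_t|_2^2=\operatorname{tr}\Gamma_t\sim t\operatorname{tr}\Sigma$. This completes the proof of Theorem 1. ∎

### Proof of Theorem 2

Extend the matching at each site to a rule as follows. Call an arrival *irregular* if its edge has already been used at that site, for either an arrival or an exit. Until the first irregular arrival, follow the matching. The exits used up to then are distinct.

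From the first irregular arrival on, use the remaining exits in some order, and then repeat the list of all $2d$ exits periodically. Choose the order so that the second exit from the site is not the edge of the first arrival.

This rule satisfies (R1) and is always sealed. Its first exit is uniform on the $2d-1$ non-backtracking directions, so (R2) holds. The conclusions of Theorem 1 therefore apply to the resulting walk.

Suppose this walk never returns to the origin. As long as all arrivals have been regular, the edges used at each site form matched pairs. So each exit is along an edge not yet traversed, and the next arrival is again regular. By induction, the walk coincides with the light ray forever.

By part 1 of Theorem 1, the ray is therefore infinite with probability tending to $1$ as $d\to\infty$. The existence of an infinite trajectory is translation invariant, so by ergodicity it has probability one. ∎
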